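\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\title[Steady Boltzmann flows without angular cutoff]{Large Data Steady Solutions of the Boltzmann Equation without Angular Cutoff in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ds}{\mathsf{d}}

\begin{document}

\begin{abstract}
We prove that the steady Boltzmann equation without angular cutoff has a renormalized solution in a bounded three-dimensional domain, for every inflow with finite fluxes of mass, energy and entropy. The domain may contain a convex body which reflects diffusely at a non-uniform temperature. All repulsive inverse power potentials decaying faster than the Coulomb potential are covered, and no parameter is assumed small. The theorem of Arkeryd and Nouri \cite{AN02} for the inflow problem requires both Grad's cutoff and a truncation of the kernel at small velocities. We remove both. The main new step is an inequality in the velocity variable which, together with Serre's compensated integrability, controls the renormalized collision operator without any bound on the mass. We also show that the defect measure tends to zero as the renormalization is removed.
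\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We construct steady flows of a rarefied gas which are far from equilibrium and whose molecules interact through long range forces. These are solutions $f=f(x,v)\ge0$ of
\begin{equation}\label{eq:B}
v\cdot\nabla_x f=Q(f):=\int_{\R^3\times\mathbb S^2}B\,(f'f_*'-ff_*)\dd v_*\dd\sigma,\qquad (x,v)\in\Omega\times\R^3 .
\end{equation}
As usual $f_*,f',f_*'$ are the values of $f(x,\cdot)$ at $v_*$ and at
\[ v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|z|}2\sigma,\qquad z=v-v_* , \]
and $\theta$ denotes the angle between $z$ and $\sigma$. After the standard symmetrization the kernel is supported in $\theta\le\pi/2$. There we assume
\begin{equation}\label{eq:kernel}
\begin{gathered}
B=|z|^\gamma b(\theta),\qquad C_b^{-1}\theta^{-2-2s}\le b(\theta)\le C_b\,\theta^{-2-2s},\\
-3<\gamma\le1,\qquad 0<s<1,\qquad \gamma+2s<2 .
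\end{gathered}
\end{equation}
The potential $r^{-p}$ gives $\gamma=1-4/p$ and $s=1/p$, so every $p>1$ is included. The Knudsen number is absorbed into $b$.

The domain is $\Omega=\mathcal O\setminus K$. Here $\mathcal O\subset\R^3$ is a bounded open set with $C^2$ boundary, and $K\subset\mathcal O$ is either empty or a compact convex body with $C^2$ boundary. Let $\n$ be the outward normal of $\Omega$. We write $\Gamma^\pm$ and $\Sigma^\pm$ for the parts of $\partial\mathcal O\times\R^3$ and $\partial K\times\R^3$ on which $\pm v\cdot\n>0$, and we give them the measure $\mathrm d\xi=|v\cdot\n|\dd S\dd v$. The incoming trace $f^-$ and the outgoing trace $f^+$ must satisfy
\begin{equation}\label{eq:bc}
f^-=f_b\ \text{ on }\Gamma^-,\qquad f^-=jM_w\ \text{ on }\Sigma^-,\qquad j(x)=\int_{v\cdot\n>0}f^+\,v\cdot\n\dd v ,
\end{equation}
where $M_w=(2\pi T_w^2)^{-1}\exp(-|v|^2/2T_w)$ has unit flux. On the measurable data $f_b\ge0$ and $T_w(x)$ we assume only
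\begin{equation}\label{eq:data}
\int_{\Gamma^-}f_b\,(1+|v|^2+|\log f_b|)\dd\xi<\infty,\qquad 0<\inf T_w\le\sup T_w<\infty .
\end{equation}

For a function $h\ge0$ of $v$ we use the moments
\[ \rho(h)=\int h\dd v,\qquad E(h)=\int|v|^2h\dd v,\qquad \PP(h)=\int v\otimes v\,h\dd v, \]
and the entropy dissipation
\[ D_B(h)=\frac14\int B\,\ds(h)\dd v\dd v_*\dd\sigma,\qquad \ds(h)=(h'h_*'-hh_*)\log\frac{h'h_*'}{hh_*} . \]
We set $\ds=0$ if both products vanish and $\ds=\infty$ if exactly one does.

\subsection{Previous work}
Near a Maxwellian, steady solutions with Grad's angular cutoff were constructed by Guiraud \cite{G70}, by Ukai and Asano for the flow past an obstacle \cite{UA83}, and by Esposito, Guo, Kim and Marra for non-isothermal walls \cite{EGKM13}. Soft potentials are treated in \cite{DHWZ19}. For long range forces the theory in bounded domains is more recent. Deng \cite{D23} proves stability of the Maxwellian for the equation without cutoff, and Kim and Seo \cite{KS26} construct boundary driven steady states of the Landau equation. These results are all perturbative.

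For large data the main results are due to Arkeryd and Nouri. They obtain $L^1$ solutions in a slab \cite{AN00} and between coaxial cylinders \cite{AN05}. Without symmetry, the closest result to ours is \cite{AN02}, which solves the inflow problem when the collision operator is truncated for small velocities. Such a truncation is still present in their recent work in the plane \cite{AN25}. These papers also assume Grad's cutoff. We know of no large data existence theorem for \eqref{eq:B} in a three-dimensional domain for any kernel of the form \eqref{eq:kernel}.

The time dependent problem is much better understood. DiPerna and Lions \cite{DL89} constructed renormalized solutions with cutoff, and Mischler \cite{M10} obtained the diffuse boundary condition for them. Alexandre and Villani \cite{AV02} removed the cutoff, using the estimates of \cite{ADVW00}, at the price of a non-negative defect measure. See \cite{JZ19} for inflow conditions, and the preprint \cite{LN26} on solutions without defect for hard potentials. In all of this work the mass and entropy in the domain are controlled by the initial and boundary data.

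\subsection{Steady states far from equilibrium}
We have three reasons for working with \eqref{eq:kernel}--\eqref{eq:data}.
\begin{itemize}
\item A body with a diffusely reflecting surface, placed in a bounded region with prescribed inflow, is the standard configuration of rarefied aerodynamics. There $f_b$ is often a Maxwellian with a large Mach number.
\item Grad's cutoff fails for every inverse power potential.
\item A truncation at small velocities breaks Galilean invariance and removes the collisions of slow molecules. These are exactly the molecules which the steady a priori estimates fail to control.
\end{itemize}

\subsection{The Alexandre--Villani method and the problem for the steady equation}
In \cite{AV02} one writes an equation for $\beta(f)$, with $\beta$ bounded and concave. The collision term splits into a non-negative part and a part which is bilinear in $f$ and a bounded function of $f$. The bilinear part is controlled by the mass and the energy, and the entropy makes it uniformly integrable.

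For \eqref{eq:B} the entropy balance still bounds $\int D_B(f)\dd x$, and the multiplier $x\cdot v$ bounds $\int E(f)\dd x$. However, neither gives a bound on the mass or on $\int f\log f$. Apart from terms controlled by $E$, what we need is uniform integrability in $x$ of $W(f(x,\cdot))$, where
\begin{equation}\label{eq:W}
W(h)=W_{r,R}(h)=\iint_{|v|,|v_*|\le R,\ |v-v_*|\ge r}\min(h,1)\,h_*\dd v\dd v_*,\qquad 0<r<1<R .
\end{equation}
The dissipation and the energy cannot give this by themselves. A centred Maxwellian with large density $\rho$ and temperature $1/\log\rho$ has $D_B=0$ and $E=3\rho/\log\rho$, while $W$ is of order $\rho$.

We therefore look for a macroscopic quantity which compensates for the vanishing of $D_B$ on local equilibria. Conservation of momentum says that $\PP(f)$ is divergence free. By a theorem of Serre \cite{S18} this bounds $\int\sqrt{\det\PP(f)}\dd x$, and in the example $\sqrt{\det\PP}=(\rho/\log\rho)^{3/2}\gg\rho$. We will prove that, uniformly over all $h$,
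\begin{equation}\label{eq:keyintro}
W(h)=o\Big(1+E(h)+D_B(h)+\sqrt{\det\PP(h)}\Big)\qquad\text{as }\rho(h)\to\infty .
\end{equation}
This is the main new ingredient. It shows that mass which concentrates along a sequence of approximate solutions stops interacting with the rest of the gas. A second new ingredient is a pointwise inequality, \eqref{eq:point} below, which bounds the defect measure by the entropy dissipation.

\subsection{Results}
Primes are reserved for collisions, so we denote derivatives of scalar functions by dots. Let $\mathcal B$ be the set of concave $\beta\in C^2([0,\infty))$ such that $\beta(0)=0$, $\dot\beta(0)=1$ and $\dot\beta$ has compact support. Put
\[ \kappa(\beta)=\sup_{t\ge0}t|\ddot\beta(t)| . \]
We call a sequence $\beta_k\in\mathcal B$ \emph{exhausting} if $\beta_k(t)\to t$ for every $t$ and $\kappa(\beta_k)\to0$. An example is
\begin{equation}\label{eq:betak}
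\dot\beta_k(t)=\chi\big(k^{-1}\log(1+t)\big),
\end{equation}
where $\chi$ is smooth, non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\R^3_*=\R^3\setminus\{0\}$. A \emph{test function} is an element of $C_c^\infty(\R^3\times\R^3_*)$. We write $Q_\delta=Q_\delta^+-Q_\delta^-$ for the operator with kernel $B\mathbf 1_{\theta>\delta}$, split into gain and loss.

\begin{defn}\label{def:sol}
A measurable $f\ge0$ on $\Omega\times\R^3$ is a renormalized solution of \eqref{eq:B}, \eqref{eq:bc}, with outgoing trace $0\le f^+\in L^1(\Gamma^+\cup\Sigma^+,\mathrm d\xi)$, if the following hold.
\begin{enumerate}
\item $\rho(f)<\infty$ for almost every $x$, and $\int_\Omega(E(f)+D_B(f))\dd x<\infty$.
\item For all $\beta\in\mathcal B$, $\delta>0$ and test functions $\varphi$, the functions $\varphi\dot\beta(f)Q^\pm_\delta(f)$ are integrable.
\item Let $f^-$ be defined by \eqref{eq:bc}. For each $\beta\in\mathcal B$ there is a finite signed measure $\mu_\beta$ on $\overline\Omega\times\R^3_*$ such that, for every test function, the limit below exists and
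\begin{multline}\label{eq:weak}
\int_{\Gamma^+\cup\Sigma^+}\beta(f^+)\varphi\dd\xi-\int_{\Gamma^-\cup\Sigma^-}\beta(f^-)\varphi\dd\xi-\int_{\Omega\times\R^3}\beta(f)\,v\cdot\nabla_x\varphi\\
=\lim_{\delta\to0}\int_{\Omega\times\R^3}\varphi\,\dot\beta(f)Q_\delta(f)+\int\varphi\dd\mu_\beta .
\end{multline}
\item For every exhausting sequence, $\mu_{\beta_k}\to0$ in total variation.
\end{enumerate}
\end{defn}

\begin{remark}
Condition (4) is modelled on renormalized solutions of elliptic equations \cite{DMOP99}, and is not part of the definition in \cite{AV02}. It implies that $f$ determines $f^+$. Using \eqref{eq:betak}, it also implies that $v\cdot\nabla_xf=\lim_{\delta\to0}Q_\delta(f)$ in distributions, with no defect, on any open subset of $\Omega\times\R^3_*$ where $f$ is bounded.

No source is hidden at $v=0$. For $\varphi\in C_c^\infty(\R^6)$ we may insert $\varphi\,(1-\chi(|v|/a))$ in \eqref{eq:weak} and let $a\to0$. Then \eqref{eq:weak} holds for $\varphi$, with the collision term read as a principal value at $v=0$.
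\end{remark}

\begin{thm}\label{main}
Assume \eqref{eq:kernel} and \eqref{eq:data}. Then \eqref{eq:B}, \eqref{eq:bc} has a renormalized solution. It satisfies the mass balance
\[ \int_{\Gamma^+}f^+\dd\xi=\int_{\Gamma^-}f_b\dd\xi . \]
Moreover, for every $\beta\in\mathcal B$ the restriction of $\mu_\beta$ to $x\notin\partial K$ is non-negative and has mass at most $C\kappa(\beta)$, where $C$ depends only on $\Omega$, $f_b$ and $T_w$.
\end{thm}

\subsection{Perspectives}
Our solution has finite energy, so the molecules with speed above any $a>0$ have finite mass. We do not prove that the total mass is finite, or that $\rho(f)>0$ almost everywhere. Both questions seem to require a lower bound on the local temperature. We make no claim about uniqueness or regularity.

One would also like to treat a closed container, or an exterior domain. We bound the flux on $\partial K$ by comparing the pressure on the body with the fluxes through $\partial\mathcal O$, and this needs a prescribed inflow at finite distance. Finally, the Landau equation with Coulomb interaction is not covered, since the proof of Lemma \ref{grazing} uses $\gamma>-3$.

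\section{Proofs for General Long Range Kernels}\label{proofs}

We work with solutions of a truncated and damped equation, which are constructed in the appendix. Let
\[ \Psi_n(t)=\min(t^\gamma,n),\qquad B_n=\Psi_n(|z|)\,b(\theta)\mathbf 1_{\theta\ge1/n},\qquad B_0=\min(|z|,|z|^{-3})\mathbf 1_{\pi/3\le\theta\le\pi/2}. \]
Then $B_0\le CB_n$ for all $n\ge1$. We write $Q_{B_n}$ for the operator with kernel $B_n$, and abbreviate $D_n=D_{B_n}$ for $n\ge0$. The approximate equation is
\begin{equation}\label{eq:app}
\frac1nf_n+v\cdot\nabla_xf_n=\lambda_nQ_{B_n}(f_n),\qquad \lambda_n(x)=\Big(1+\frac{\rho(f_n)}n\Big)^{-1},
\end{equation}
with the boundary conditions \eqref{eq:bc}. The factor $\lambda_n$ is taken from \cite{DL89}.

We use three standard facts. First, the involutions $(v,v_*,\sigma)\mapsto(v',v_*',z/|z|)$ and $(v,v_*,\sigma)\mapsto(v_*,v,-\sigma)$ preserve $|z|$, $\theta$ and the measure. Second, for $A>1$,
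\begin{equation}\label{eq:A}
h'h_*'\le A\,hh_*+\frac{\ds(h)}{\log A},\qquad hh_*\le A\,h'h_*'+\frac{\ds(h)}{\log A}.
\end{equation}
Third, fix $\theta$, put $c=\cos(\theta/2)$, and let $\langle\cdot\rangle$ be the mean over the circle of vectors $\tilde z$ with $|\tilde z|=|z|$ which make an angle $\theta/2$ with $z$. As the azimuth of $\sigma$ varies, $v'=v_*+c\tilde z$ and $v_*'=v-c\tilde z$ with $\tilde z$ uniform on this circle. In polar coordinates $z$ and $\tilde z$ play symmetric roles. A dilation then gives
\begin{equation}\label{eq:cv}
\int\langle\Xi(z,c\tilde z)\rangle\dd z=c^{-3}\int\langle\Xi(\tilde z/c,z)\rangle\dd z
\end{equation}
for measurable $\Xi\ge0$. This is the change of variables in the cancellation lemma of \cite{ADVW00}.

Let $\BB_R=\{|v|\le R\}$, $\M=e^{-|v|^2}$ and $\Phi(t)=t\log t-t+1$. We need the entropy and the Darroz\`es--Guiraud boundary term \cite{DG66},
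\[ \mathcal H(f)=\int_{\Omega\times\R^3}\M\,\Phi\Big(\frac f\M\Big),\qquad \mathcal I(f)=\int_{\Sigma^+}jM_w\,\Phi\Big(\frac{f^+}{jM_w}\Big)\dd\xi , \]
where the last integrand is zero if $j=0$. We note that
\begin{equation}\label{eq:ui}
t\le Am+\frac{m\,\Phi(t/m)}{\log A-1}\qquad(t\ge0,\ m>0,\ A>e).
\end{equation}

\begin{lemma}\label{approx}
For each $n\ge1$, the problem \eqref{eq:app}, \eqref{eq:bc} has a solution $f_n\ge0$ such that $(1+|v|^2)f_n$ is integrable on $\Omega\times\R^3$ and on the boundary. With $C=C(\Omega,f_b,T_w)$ it satisfies
\begin{equation}\label{eq:ent}
\frac1n\mathcal H(f_n)+\int_{\Gamma^+}\M\,\Phi\Big(\frac{f_n}\M\Big)\dd\xi+\mathcal I(f_n)+\int_\Omega\lambda_nD_n(f_n)\dd x\le C+C\int_{\Sigma^+\cup\Sigma^-}(1+|v|^2)f_n\dd\xi .
\end{equation}
\end{lemma}

The plan is as follows. We first bound the boundary fluxes, the energy and $\sqrt{\det\PP}$ uniformly in $n$, and prove \eqref{eq:keyintro}. We use this to control the grazing collisions. Next we show that $f_n$ converges almost everywhere. We then pass to the limit in the remaining collisions and on the boundary.

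Serre's theorem \cite{S18} is used in this form. If $\mathbb A\in L^1(\R^3)$ is a compactly supported field of positive semi-definite symmetric matrices, and $\operatorname{div}\mathbb A$ is a finite measure, then
\begin{equation}\label{eq:serre}
\int\sqrt{\det\mathbb A}\dd x\le C\|\operatorname{div}\mathbb A\|_{TV}^{3/2}.
\end{equation}
Define
\[ G(h)=1+E(h)+D_0(h)+\sqrt{\det\PP(h)} . \]

\begin{lemma}\label{bounds}
The left side of \eqref{eq:ent} and the quantities
\[ \int_{\partial\Omega\times\R^3}(1+|v|^2)f_n\dd\xi,\qquad\int_\Omega E(f_n)\dd x,\qquad\int_\Omega\sqrt{\det\PP(f_n)}\dd x \]
are bounded by $C(\Omega,f_b,T_w)$. In particular $\int\lambda_nG(f_n)\dd x$ is bounded. Also $\int_{\Gamma^+}f_n\dd\xi\to\int_{\Gamma^-}f_b\dd\xi$.
\end{lemma}
\begin{proof}
Let $J=\int_{\Sigma^+}f_n\dd\xi=\int_{\Sigma^-}f_n\dd\xi$. The balances of mass and energy give
\begin{gather}
\frac1n\int f_n+\int_{\Gamma^+}f_n\dd\xi=\int_{\Gamma^-}f_b\dd\xi,\label{eq:mass}\\
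\frac1n\int|v|^2f_n+\int_{\Gamma^+\cup\Sigma^+}|v|^2f_n\dd\xi\le C(1+J).\label{eq:energy}
\end{gather}
If $K\ne\emptyset$, let $q(x)=\operatorname{dist}(x,K)$. This function is convex, it is $C^2$ on $\overline\Omega$, and $\nabla q=-\n$ on $\partial K$. Multiply \eqref{eq:app} by the collision invariant $v\cdot\nabla q$ and integrate. Since $\nabla^2q\ge0$,
\[ \int_{\Sigma^+\cup\Sigma^-}|v\cdot\n|f_n\dd\xi\le\frac1n\int|v|f_n+\int_{\Gamma^+\cup\Gamma^-}|v|f_n\dd\xi\le C\sqrt{1+J}. \]
The last step uses Cauchy--Schwarz, \eqref{eq:mass} and \eqref{eq:energy}. By \eqref{eq:bc} the left side is at least $J/C$. Hence $J\le C$, which bounds the boundary fluxes and the right side of \eqref{eq:ent}.

The multiplier $x\cdot v$ now gives
\[ \int_\Omega E(f_n)\dd x=\frac1n\int(x\cdot v)f_n+\int_{\partial\Omega\times\R^3}(x\cdot v)(v\cdot\n)f_n\dd S\dd v\le C . \]
Extend $\PP(f_n)$ by zero outside $\Omega$. By the momentum balance, its divergence is a measure of mass at most $n^{-1}\int|v|f_n+\int|v|f_n\dd\xi\le C$. So \eqref{eq:serre} applies.

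Finally, \eqref{eq:ui} with $m=\M$ gives $n^{-1}\int f_n\le CA/n+C/(\log A-1)$ for every $A>e$. Thus $n^{-1}\int f_n\to0$, and we conclude by \eqref{eq:mass}.
\end{proof}

We now prove the inequality which replaces the bound on the mass.

\begin{lemma}\label{key}
Let $0<r<1<R$ and $\eta>0$. There is $\rho_0$ such that every $h\ge0$ with $\rho_0\le\rho(h)<\infty$ and $E(h)<\infty$ satisfies
\[ W_{r,R}(h)\le\eta\,G(h). \]
\end{lemma}
\begin{proof}
Write $\rho=\rho(h)$. Constants depend only on $r,R,\eta$, and $\rho$ is large in terms of these. Since $W\le|\BB_R|\rho$, we may assume $G(h)\le|\BB_R|\rho/\eta$. The probability density $F=h/\rho$ then satisfies
\[ E(F)\le C,\qquad D_0(F)\le C/\rho,\qquad\det\PP(F)\le C/\rho . \]
In particular there is a unit vector $e$ with $\int(v\cdot e)^2F\dd v\le C\rho^{-1/3}$. Put $\ell=\rho^{-1/7}$.

\emph{Step 1: half of the mass lies in a ball of radius $\ell$.} Choose $L\le C$ such that $(F\otimes F)(|z|>L)\le1/4$, and let
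\[ S=\{\ell\le|z|\le L,\quad\pi/3\le\theta\le\pi/2,\quad|\sigma\cdot e|\ge1/8\}. \]
The band $\pi/3\le\theta\le\pi/2$ has area $\pi$, and the band $|\sigma\cdot e|<1/8$ has area $\pi/2$. On $S$ we have $B_0\ge\ell$ and $|(v'-v_*')\cdot e|\ge\ell/8$. By \eqref{eq:A} with $A=2$, the first involution and Chebyshev's inequality,
\[ \frac\pi2(F\otimes F)(\ell\le|z|\le L)\le2\int_SF'F_*'+\frac{CD_0(F)}\ell\le\frac C{\ell^2\rho^{1/3}}+\frac C{\ell\rho}. \]
The right side tends to zero as $\rho\to\infty$. Therefore $(F\otimes F)(|z|<\ell)\ge1/2$, and there is $u$ with
\[ \int_{|v-u|<\ell}h\dd v\ge\rho/2 . \]
The bound on $E(F)$ gives $|u|\le C$.

\emph{Step 2: little mass lies away from this ball.} For $0\le i\le15$ put
\[ t_i=4^{-i}r/2,\qquad U_i=\{t_i\le|v-u|\le R+|u|+i\},\qquad N_i=\int_{U_i}h\dd v . \]
We may assume $6\ell\le t_{15}$. For $i<15$, let $S_i$ be the set of collisions with $v\in U_i$, $|v_*-u|<\ell$ and $\pi/3\le\theta\le\pi/2$. On $S_i$ we have $|z|\ge t_i-\ell$ and $B_0\ge1/C$. Both $|v'-v_*|$ and $|v_*'-v_*|$ lie between $|z|/2$ and $|z|$, so $v',v_*'\in U_{i+1}$.

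For a pair with $|z|\ge t_i/2$, the set of $\sigma$ such that $|v_*'-u|<\ell$ has area at most $C\ell^2$. The first involution therefore gives
\[ \int_{S_i}h'h_*'\le C\ell^2N_{i+1}^2\le C\ell^2\rho N_{i+1}. \]
On the other hand $\int_{S_i}hh_*\ge\pi\rho N_i/2$. Using \eqref{eq:A} with $A=1/\ell$ we find
\[ \rho N_i\le C\ell\,\rho N_{i+1}+\frac{CD_0(h)}{\log\rho}. \]
We iterate fifteen times. Since $\ell^{15}\rho N_{15}\le\rho^{-1/7}$, we obtain
\[ \rho N_0\le C\rho^{-1/7}+\frac{CD_0(h)}{\log\rho}. \]
If $v,v_*\in\BB_R$ and $|v-v_*|\ge r$, then one of the two lies in $U_0$. Hence $W\le2\rho N_0$, and this is at most $\eta(1+D_0(h))$ for large $\rho$.
\end{proof}

Taking $\eta=1$, and using $W\le|\BB_R|\rho_0$ where $\rho<\rho_0$, we deduce from Lemma \ref{bounds} that
\begin{equation}\label{eq:Wbound}
\sup_n\int_\Omega\lambda_nW_{r,R}(f_n)\dd x<\infty .
\end{equation}

We turn to the grazing collisions. For $\beta\in\mathcal B$ and an interval of angles $\Theta$, let
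\[ I_n^\Theta(\varphi)=\int\lambda_nB_n\mathbf 1_{\theta\in\Theta}\,(f_n'f_{n*}'-f_nf_{n*})\,\dot\beta(f_n)\varphi\dd\sigma\dd v_*\dd v\dd x , \]
and let $I_n=I_n^{(0,\pi/2]}$. For $0<a<1$ put $V_a=\{a\le|v|\le1/a\}$. We write $\|\varphi\|_*=\sup_x\|\varphi(x,\cdot)\|_{C^2}$.

\begin{lemma}\label{grazing}
Fix $\beta$ and $a$. There is a bounded function $\omega$, independent of $n$, with $\omega(\delta)\to0$ as $\delta\to0$, for which the following holds. If $\Theta\subset(0,\delta]$, and $\varphi$ is a test function supported in $\R^3\times V_a$ which is non-negative on $\Omega\times\R^3$, then
\[ -\omega(\delta)\|\varphi\|_*\le I_n^\Theta(\varphi)\le C_0\kappa(\beta)\|\varphi\|_\infty+\omega(\delta)\|\varphi\|_* . \]
Here $C_0=C_0(\Omega,f_b,T_w)$. Without the sign condition on $\varphi$ we have $|I_n(\varphi)|\le C_{\beta,a}\|\varphi\|_*$.
\end{lemma}
\begin{proof}
Fix $x$, and write $h=f_n(x,\cdot)$, $\kappa=\kappa(\beta)$ and $\hat B=B_n\mathbf 1_{\theta\in\Theta}$. Since $\hat B$ is bounded and $h\in L^1$, the integrals below can be split freely.

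\emph{Step 1: the bilinear terms.} Here we follow \cite{AV02}, keeping track of where the velocities lie. For $0\le g\le C\min(h,1)$ define
\[ \mathcal L_1(g)=\int\hat Bh_*g(\varphi'-\varphi),\quad\mathcal L_2(g)=\int\hat Bh_*(g'\varphi'-g\varphi),\quad\mathcal L_3(g)=\int\hat Bh_*g'(\varphi-\varphi'). \]
We claim that for $r\le a/4$ and $R\ge8/a$,
\begin{equation}\label{eq:lin}
|\mathcal L_i(g)|\le C\|\varphi\|_*\Big((r^{3+\gamma}+R^{\gamma+2s-2})E(h)+C_{r,R}\,\delta^{2-2s}W_{r,R}(h)\Big).
\end{equation}
By \eqref{eq:cv},
\[ \mathcal L_i(g)=2\pi\int_{\Theta\cap[1/n,\pi/2]}b(\theta)\sin\theta\iint h_*g\,k_i\dd v\dd v_*\dd\theta, \]
where
\begin{align*}
k_1&=\Psi_n(|z|)\,\langle\varphi(v_*+c\tilde z)-\varphi(v)\rangle,\\
k_2&=\big(c^{-3}\Psi_n(|z|/c)-\Psi_n(|z|)\big)\varphi(v),\\
k_3&=c^{-3}\Psi_n(|z|/c)\,\langle\varphi(v_*+\tilde z/c)-\varphi(v)\rangle .
\end{align*}
The points $w=v_*+c^{\pm1}\tilde z$ satisfy $|w-v|\le\theta|z|$. They also satisfy $|\langle w-v\rangle|\le\theta^2|z|$, because $\langle\tilde z\rangle=cz$. Moreover $\log\Psi_n(t)$ is $3$-Lipschitz as a function of $\log t$. Taylor's formula gives
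\begin{equation}\label{eq:ki}
|k_i|\le C\|\varphi\|_*\,\theta^2(1+|z|)^2|z|^\gamma ,
\end{equation}
and $k_i=0$ unless $v$ or one of the points $w$ lies in $V_a$. We divide the set where $k_i\ne0$ into three parts.

If $|z|<r$ then $|v_*|\ge a/2$. By \eqref{eq:ki} this part contributes at most $C\|\varphi\|_*r^{3+\gamma}E(h)$.

If $|z|\ge r$ and $|v_*|\le R/4$, then $|v|\le|v_*|+\sqrt2(|v_*|+1/a)\le R$. This part gives the last term in \eqref{eq:lin}.

If $|v_*|>R/4$ then $|z|$ is comparable to $|v_*|$, and
\[ \int|k_i|\dd v\le C\|\varphi\|_*|v_*|^\gamma\min(1,\theta^2|v_*|^2). \]
Indeed, when $\theta|v_*|\le1$ the function $k_i$ is supported in a fixed ball and we use \eqref{eq:ki}. Otherwise we estimate its two terms separately, using \eqref{eq:cv}. Integration in $\theta$ produces $C\|\varphi\|_*|v_*|^{\gamma+2s}$. Since $g$ is bounded, this gives the remaining term in \eqref{eq:lin}.

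\emph{Step 2: the decomposition.} Put
\[ \zeta(t)=\beta(t)-t\dot\beta(t),\qquad\Upsilon(p,q)=\beta(p)+\dot\beta(p)(q-p)-\beta(q)\ge0 . \]
Then $0\le\zeta\le\beta\le C\min(t,1)$. As in \cite{AV02}, the first involution gives
\begin{equation}\label{eq:dec}
\int\hat B(h'h_*'-hh_*)\dot\beta(h)\varphi=\mathcal R+\mathcal L_1(\beta(h))-\mathcal L_2(\zeta(h)),\qquad\mathcal R=\int\hat Bh_*'\Upsilon(h,h')\varphi\ge0 .
\end{equation}

\emph{Step 3: the non-negative term.} Let $y=\dot\beta(h)-\dot\beta(h')$ and $Z=h_*'\Upsilon(h,h')+h_*\Upsilon(h',h)$. We claim that
\begin{equation}\label{eq:point}
(h'h_*'-hh_*)\,y\le4\kappa\,\ds(h)+\tfrac12Z .
\end{equation}
By symmetry we may assume $h\le h'$, so that $\tau=y/\kappa\ge0$. If $h'h_*'\le hh_*$ there is nothing to prove. If $h'h_*'\ge e^{\tau/4}hh_*$, the left side is at most $4\kappa\,\ds(h)$. In the remaining case $h>0$, and the left side is at most
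\[ \kappa hh_*\,\tau(e^{\tau/4}-1)\le\tfrac12\kappa hh_*(e^\tau-1-\tau), \]
as one sees by comparing power series. The definition of $\kappa$ gives $\dot\beta(t)-\dot\beta(h')\ge y-\kappa\log(t/h)$ for $t\ge h$, and in particular $h'\ge he^\tau$. Hence
\[ \Upsilon(h',h)=\int_h^{h'}\big(\dot\beta(t)-\dot\beta(h')\big)\dd t\ge\kappa\int_h^{he^\tau}\Big(\tau-\log\frac th\Big)\dd t=\kappa h(e^\tau-1-\tau). \]
This proves \eqref{eq:point}.

Expanding the definitions, we also have
\[ (h'h_*'-hh_*)\,y=Z+(h_*'-h_*)\big(\zeta(h')-\zeta(h)\big). \]
Combine this with \eqref{eq:point}, multiply by $\hat B(\varphi+\varphi')$ and integrate. By the first involution,
\[ \mathcal R\le\frac12\int\hat BZ(\varphi+\varphi')\le32\kappa\|\varphi\|_\infty D_n(h)+2\int\hat Bh_*\big(\zeta(h')-\zeta(h)\big)(\varphi+\varphi'). \]
The last integral equals $(2\mathcal L_2+\mathcal L_3-\mathcal L_1)(\zeta(h))$.

Now multiply \eqref{eq:dec} by $\lambda_n$ and integrate in $x$. By \eqref{eq:lin}, \eqref{eq:Wbound} and Lemma \ref{bounds}, the first assertion holds with
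\[ \omega(\delta)=C\inf_{r,R}\big(r^{3+\gamma}+R^{\gamma+2s-2}+C_{r,R}\,\delta^{2-2s}\big), \]
which tends to zero by \eqref{eq:kernel}. For the last assertion, fix a test function $\bar\varphi\ge0$ equal to $1$ on $\Omega\times V_a$. Apply the first assertion, with a smaller $a$, to $\varphi+\|\varphi\|_\infty\bar\varphi$ and to $\bar\varphi$.
\end{proof}

The next lemma gives compactness in $v$, following the approach of \cite{L98,V99}. It relies on Lions' theorem on the gain term \cite{L94}: if $\tilde B=\tilde\Psi(|z|)\tilde b(\theta)$ with $\tilde\Psi\in C_c^\infty(0,\infty)$ and $\tilde b\in C_c^\infty(0,\pi)$, then
\begin{equation}\label{eq:lions}
\Big\|\int\tilde B\,g_*'u'\dd v_*\dd\sigma\Big\|_{H^1(\R^3)}\le C_{\tilde B}\|g\|_{L^1}\|u\|_{L^2}.
\end{equation}
We write $m_R(h)=\int_{\BB_R}\min(h,1)\dd v$.

\begin{lemma}\label{velocity}
Let $R>1$ and $A,\epsilon,\eta>0$. There are $n_0$ and a compact set $\mathcal C\subset L^1(\BB_R)$ with the following property. If $n\ge n_0$ and $h\ge0$ satisfies
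\[ m_R(h)\ge\epsilon,\qquad\rho(h)+D_n(h)\le A, \]
then $h$ lies within distance $\eta$ of $\mathcal C$ in $L^1(\BB_R)$.
\end{lemma}
\begin{proof}
Take $r<1$ with $|\BB_r|\le\epsilon/2$. Fix $\tilde\Psi\in C_c^\infty(0,\infty)$ which is positive on $[r,3R]$ and satisfies $0\le\tilde\Psi(t)\le\min(t,t^{-3})$. Given $N$, choose $\tilde b\in C_c^\infty(0,\pi/2)$ with $0\le\tilde b\le b$ and $\int\tilde b\dd\sigma\ge N$. Then $\tilde B\le B_n$ for large $n$. Constants written $C$ do not depend on $N$.

Put $u=\sqrt h$. We use $(\sqrt p-\sqrt q)^2\le p\log(p/q)-p+q$ for the pairs $(h,h')$, $(h_*,h_*')$ and $(h'h_*',hh_*)$. This gives
\[ h_*(u'-u)^2\le\ds(h)+(hh_*-h'h_*')+h_*(h'-h)+h(h_*'-h_*), \]
which also holds, by inspection, when some of the values vanish. Integrate against $\tilde B$. The second term on the right has integral zero. By \eqref{eq:cv}, the last two contribute at most $C\rho(h)^2\int\theta^2b\dd\sigma$. So, with $g=\min(h,1)\mathbf 1_{\BB_R}$,
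\[ \int\tilde B\,g_*'(u'-u)^2\le\int\tilde B\,h_*(u'-u)^2\le C . \]
Define $\nu=\int\tilde Bg_*'\dd v_*\dd\sigma$ and $U=\int\tilde Bg_*'u'\dd v_*\dd\sigma$. By \eqref{eq:cv}, $\nu$ is the convolution of $g$ with the smooth function $\int\tilde b\,c^{-3}\tilde\Psi(|\cdot|/c)\dd\sigma$. Since $g$ has mass at least $\epsilon/2$ outside any ball of radius $r$, we have $\nu\ge N/C$ on $\BB_R$. By Cauchy--Schwarz,
\[ \int_{\BB_R}\Big|u-\frac U\nu\Big|^2\dd v\le\frac CN\int\tilde B\,g_*'(u'-u)^2\le\frac CN . \]
For fixed $N$, the functions $U/\nu$ are bounded in $H^1(\BB_R)$ by \eqref{eq:lions}. Their squares therefore lie in a compact subset of $L^1(\BB_R)$. It remains to take $N$ large.
\end{proof}

We check that this lemma applies at most of the points where gas is present. If $m_R(h)\ge\epsilon$ and $|\BB_r|\le\epsilon/2$, then $\rho(h)\le2W_{r,R}(h)/\epsilon+E(h)$. By \eqref{eq:Wbound} and Lemma \ref{bounds},
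\begin{equation}\label{eq:present}
\int_{\{m_R(f_n)\ge\epsilon\}}\lambda_n\big(\rho(f_n)+D_n(f_n)\big)\dd x\le C_{R,\epsilon}.
\end{equation}
Since $\lambda_n=1-\lambda_n\rho(f_n)/n$, we have $\lambda_n\ge1/2$ wherever $\lambda_n\rho(f_n)\le n/2$. Chebyshev's inequality now gives
\begin{equation}\label{eq:bad}
\big|\{x:\ m_R(f_n)\ge\epsilon,\ \rho(f_n)+D_n(f_n)>A\}\big|\le\frac{2C_{R,\epsilon}}A\qquad(n\ge A).
\end{equation}

\begin{lemma}\label{strong}
Along a subsequence, $f_n\to f$ almost everywhere, and $\lambda_n\to1$ almost everywhere on $\{x:\rho(f)>0\}$. The limit satisfies condition (1) of Definition \ref{def:sol}.
\end{lemma}
\begin{proof}
Fix $\beta\in\mathcal B$ and let $g_n=\beta(f_n)$. We first show that $\int g_n\psi\dd v$ is relatively compact in $L^1_{\rm loc}(\Omega)$ for $\psi\in C_c^\infty(\R^3_*)$. This is an averaging lemma of the kind used in \cite{AV02}, and we include the short proof.

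Let $u$ be $g_n$ multiplied by a cutoff in $C_c^\infty(\Omega)$, and put $S=v\cdot\nabla_xu$. By \eqref{eq:app} and Lemma \ref{grazing}, $|\int S\varphi|\le C\|\varphi\|_*$ for smooth $\varphi$ supported in $\R^3\times\operatorname{supp}\psi$. For $t>0$,
\[ u(x,v)=\frac1t\int_0^tu(x-\tau v,v)\dd\tau+\int_0^t\Big(1-\frac\tau t\Big)S(x-\tau v,v)\dd\tau . \]
Integrate against $\psi(v)$ and apply a Littlewood--Paley projection $\Delta_k$ in $x$ at frequency $2^k$. By Plancherel's theorem and Cauchy--Schwarz in $v$, the first term has $L^2$ norm at most $C(t2^k)^{-1/2}$. The second has $L^1$ norm at most $Ct(1+t2^k)^2$. This follows by testing $S$ against $\psi(v)(\Delta_kw)(x+\tau v)$ with $|w|\le1$. For $t=2^{-3k/4}$ the two bounds are $C2^{-k/8}$ and $C2^{-k/4}$. They are summable and independent of $n$, which gives the compactness of the averages.

Let $\psi_\tau$ be a mollifier in $v$ supported in $\BB_\tau$. The functions $g_n*\psi_\tau$ are uniformly Lipschitz in $v$, so they are relatively compact in $L^1_{\rm loc}(\Omega\times\{|v|>\tau\})$. We claim that
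\[ \lim_{\tau\to0}\limsup_{n\to\infty}\|g_n-g_n*\psi_\tau\|_{L^1(\Omega\times\BB_{R-1})}=0 . \]
The points $x$ with $m_R(f_n)<\epsilon$ contribute at most $C\epsilon$. The set in \eqref{eq:bad} contributes $O(1/A)$ for fixed $\epsilon$. At the other points Lemma \ref{velocity} applies. Since $\beta$ is $1$-Lipschitz, they contribute at most $C\eta$ in the limit. We let $\eta\to0$, then $A\to\infty$, then $\epsilon\to0$, and the claim follows.

Thus $\beta(f_n)$ is relatively compact in $L^1_{\rm loc}(\Omega\times\R^3_*)$. A diagonal argument with the functions \eqref{eq:betak} gives $f_n\to f\in[0,\infty]$ almost everywhere. By Fatou's lemma $\int E(f)\dd x<\infty$, so $f$ is finite almost everywhere.

We have $m_R(f_n)\to m_R(f)$ for almost every $x$. By \eqref{eq:present} and the identity $1-\lambda_n=\lambda_n\rho(f_n)/n$, it follows that $\lambda_n\to1$ in measure on $\{m_R(f)>\epsilon\}$. Countably many such sets cover $\{\rho(f)>0\}$, so a subsequence converges almost everywhere there. Fatou's lemma in \eqref{eq:present} gives $\rho(f)<\infty$ almost everywhere. Finally, $\ds$ is lower semicontinuous and $D_B(f)=0$ where $\rho(f)=0$. Hence $\int D_B(f)\dd x\le\liminf\int\lambda_nD_n(f_n)\dd x<\infty$.
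\end{proof}

We can now pass to the limit in the collisions which are not grazing. This is where we need $\eta$ in Lemma \ref{key} to be arbitrarily small.

\begin{lemma}\label{nongrazing}
For $\beta\in\mathcal B$, $\delta>0$ and a test function $\varphi$, the functions $\varphi\dot\beta(f)Q_\delta^\pm(f)$ are integrable, and
\[ I_n^{(\delta,\pi/2]}(\varphi)\longrightarrow\int_{\Omega\times\R^3}\varphi\,\dot\beta(f)Q_\delta(f). \]
\end{lemma}
\begin{proof}
Let $\varphi$ be supported in $\R^3\times V_a$. We first show that
\[ X_n=\lambda_n\Psi_n(|z|)\min(f_n,1)f_{n*}\longrightarrow|z|^\gamma\min(f,1)f_*\quad\text{in }L^1(\Omega\times V_a\times\R^3). \]
Convergence holds almost everywhere by Lemma \ref{strong}. Where $\rho(f)=0$ the limit is zero whatever $\lambda_n$ does. For small $r$ and large $R$, the regions $|z|<r$ and $|v_*|>R$ contribute at most $C(r^{3+\gamma}+R^{\gamma-2})\int E(f_n)\dd x$. So it suffices to prove, on the remaining bounded region, that
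\[ \lim_{N\to\infty}\limsup_{n\to\infty}\int(X_n-N)_+=0 . \]
Constants may now depend on $r$ and $R$. Given $\eta$, take $\rho_0$ from Lemma \ref{key}. The points $x$ with $\rho(f_n)\ge\rho_0$ contribute at most $C\eta\int\lambda_nG(f_n)\dd x\le C\eta$. Among the other points, those with $m_R(f_n)<\epsilon$ contribute at most $C\rho_0\epsilon$, and those in the set \eqref{eq:bad} at most $C\rho_0C_{R,\epsilon}/A$. Choose $\epsilon$, and then $A$, so that both bounds are below $\eta$. At all remaining points, Lemma \ref{velocity} gives $\int_{\BB_R}(f_n-N')_+\dd v\le2\eta$ for large $n$, with $N'$ independent of $x$ and $n$. These points contribute at most $C\eta$ once $N\ge CN'$. This proves the convergence of $X_n$.

The loss integrand $\lambda_nB_n\mathbf 1_{\theta>\delta}\dot\beta(f_n)f_nf_{n*}$ converges almost everywhere and is at most $CX_n$. It therefore converges in $L^1$. The gain integrand $Y_n=\lambda_nB_n\mathbf 1_{\theta>\delta}\dot\beta(f_n)f_n'f_{n*}'$ also converges almost everywhere, and by \eqref{eq:A},
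\[ Y_n\le CAX_n+\frac{\lambda_nB_n\,\ds(f_n)}{\log A}. \]
So $\min(Y_n,CAX_n)$ converges in $L^1$, and it differs from $Y_n$ by at most $C/\log A$ in $L^1$. By Fatou's lemma the same bound holds for the limits. We conclude by letting $A\to\infty$.
\end{proof}

It remains to study the traces. On the body we have no entropy bound on the flux, and we use Mischler's idea \cite{M10} of combining the Darroz\`es--Guiraud term with the biting lemma. That lemma \cite{BC80} says that a bounded sequence in $L^1$ of a finite measure space has a subsequence which converges weakly on each member of an increasing sequence of sets whose complements have measure tending to zero.

\begin{lemma}\label{trace}
There are a subsequence and integrable functions $f^\pm\ge0$ which satisfy \eqref{eq:bc} and the mass balance of Theorem \ref{main}, with the following properties. For $\beta\in\mathcal B$, let $\bar\beta^\pm$ be any weak-$*$ limit point of $\beta(f_n^\pm)$. Then $\bar\beta^\pm\le\beta(f^\pm)$, with equality on $\Gamma^-$, and
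\[ \int_{\Gamma^+}\big(\beta(f^+)-\bar\beta^+\big)\dd\xi\le C\kappa(\beta),\qquad\int_{\Sigma^\pm}\big(\beta_k(f^\pm)-\bar\beta_k^\pm\big)\dd\xi\to0 \]
for every exhausting sequence $\beta_k$.
\end{lemma}
\begin{proof}
On $\Gamma^+$, Lemma \ref{bounds} and the Dunford--Pettis theorem give $f_n^+\rightharpoonup f^+$ in $L^1$, together with the mass balance. Concavity gives $\bar\beta^+\le\beta(f^+)$. The function $t\mapsto\beta(t)+\kappa(\beta)\M\Phi(t/\M)$ is convex and non-negative. By weak lower semicontinuity,
\[ \int_{\Gamma^+}\beta(f^+)\dd\xi\le\int_{\Gamma^+}\bar\beta^+\dd\xi+\kappa(\beta)\sup_n\int_{\Gamma^+}\M\,\Phi(f_n^+/\M)\dd\xi , \]
which is the first estimate.

The fluxes $j_n$ are bounded in $L^1(\partial K)$. By the biting lemma we may assume $j_n\rightharpoonup j$ in $L^1(S_i)$ for each $i$, where $S_i$ increases and $|\partial K\setminus S_i|\to0$. Then $f_n^-\rightharpoonup f^-:=jM_w$ over $S_i$. By \eqref{eq:ui} with $m=j_nM_w$ and the bound on $\mathcal I(f_n)$, the sequence $f_n^+$ is also weakly compact in $L^1$ over $S_i$. A diagonal subsequence has a limit $f^+$, which is integrable on $\Sigma^+$ by Lemma \ref{bounds}. The linear relation between $j_n$ and $f_n^+$ passes to the limit on each $S_i$. Hence \eqref{eq:bc} holds.

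Again $0\le\bar\beta_k^\pm\le\beta_k(f^\pm)\le f^\pm$. Over $S_i$, the integral of $f^\pm-\bar\beta_k^\pm$ is at most the supremum in $n$ of the integral of $f_n^\pm-\beta_k(f_n^\pm)$. The function $1-\beta_k(t)/t$ is non-decreasing in $t$ and tends to zero as $k\to\infty$. So this supremum tends to zero, by uniform integrability. Over the complement of $S_i$ we use the bound by $f^\pm$, and then let $i\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $f$ and $f^\pm$ from Lemmas \ref{strong} and \ref{trace}. Conditions (1) and (2) of Definition \ref{def:sol}, the boundary conditions and the mass balance are already proved.

Fix $\beta\in\mathcal B$, and pass to a further subsequence along which $\beta(f_n^\pm)$ converges weakly-$*$ to $\bar\beta^\pm$. Green's formula for \eqref{eq:app} reads
\[ \int\beta(f_n^+)\varphi\dd\xi-\int\beta(f_n^-)\varphi\dd\xi-\int\beta(f_n)\,v\cdot\nabla_x\varphi+\frac1n\int f_n\dot\beta(f_n)\varphi=I_n(\varphi). \]
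Since $t\dot\beta(t)$ is bounded, $I_n(\varphi)$ converges to
\[ T(\varphi)=\int\bar\beta^+\varphi\dd\xi-\int\bar\beta^-\varphi\dd\xi-\int\beta(f)\,v\cdot\nabla_x\varphi . \]
Put $T_\delta(\varphi)=\int\varphi\dot\beta(f)Q_\delta(f)$. Let $\varphi\ge0$ and $\delta_1<\delta$. We apply Lemma \ref{grazing} with $\Theta=(0,\delta]$ and with $\Theta=(\delta_1,\delta]$, and let $n\to\infty$ using Lemma \ref{nongrazing}. This gives
\begin{gather*}
-\omega(\delta)\|\varphi\|_*\le T(\varphi)-T_\delta(\varphi)\le C_0\kappa(\beta)\|\varphi\|_\infty+\omega(\delta)\|\varphi\|_*,\\
T_{\delta_1}(\varphi)\ge T_\delta(\varphi)-\omega(\delta)\|\varphi\|_* .
\end{gather*}
By the first line $T_\delta(\varphi)$ is bounded. By the second, its lower limit as $\delta\to0$ is at least its upper limit. So it has a limit $T_0(\varphi)$, and
\[ 0\le T(\varphi)-T_0(\varphi)\le C_0\kappa(\beta)\|\varphi\|_\infty . \]
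Every test function is a difference of two non-negative ones. Hence $T_0$ is defined on all test functions, and $T-T_0$ is a non-negative measure on $\overline\Omega\times\R^3_*$ with mass at most $C_0\kappa(\beta)$. Therefore \eqref{eq:weak} holds with
\[ \mu_\beta=(T-T_0)+\big(\beta(f^+)-\bar\beta^+\big)\dd\xi\big|_{\Gamma^+\cup\Sigma^+}-\big(\beta(f^-)-\bar\beta^-\big)\dd\xi\big|_{\Sigma^-}. \]
Condition (4), and the sign and size of $\mu_\beta$ away from $\partial K$, now follow from Lemma \ref{trace}.
\end{proof}

\appendix
\section{}

Here we prove Lemma \ref{approx}. We solve a resolvent problem by contraction, prove an entropy inequality for it, and then find a fixed point in the weak topology. Throughout, $n$ is fixed and $\alpha=1/n$. We write $\mathcal E(f)=\int_\Omega E(f)\dd x$ and $m_b=\int_{\Gamma^-}f_b\dd\xi$.

For $\Lambda>0$ and $S\in L^1$, let $\mathcal G_\Lambda S$ be the solution of $\Lambda f+v\cdot\nabla_xf=S$ with \eqref{eq:bc}. It is given explicitly by integration along characteristics. Indeed $K$ is convex, so a backward characteristic from $\Sigma^+$ ends on $\partial\mathcal O$. This determines $j$, and then $f$. The chain rule and Green's formula hold along characteristics, see \cite[Chapter 9]{CIP94}. They show that $\mathcal G_\Lambda$ is affine, preserves positivity and is $\Lambda^{-1}$-Lipschitz in $L^1$. They also give $\int_{\Sigma^+}f\dd\xi\le m_b+\|S\|_1$, since the trace on $\Sigma^+$ does not change if we remove the emission from the body.

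Let $\mathcal Q(f)=\lambda Q_{B_n}(f)$ with $\lambda=(1+\rho(f)/n)^{-1}$. Since $B_n$ is bounded, there is $L=L(n)$ such that $\mathcal Q$ is $L$-Lipschitz on the non-negative functions in $L^1$, and $\lambda\int B_nf_*\dd v_*\dd\sigma\le L$. In particular $\mathcal Q(f)+Lf\ge0$. From now on $\Lambda=4L$.

\begin{lemma}\label{resolvent}
Let $h\ge0$, with $\|h\|_1$, $\mathcal E(h)$ and $\mathcal H(h)$ finite. The equation
\begin{equation}\label{eq:res}
(\alpha+\Lambda)f+v\cdot\nabla_xf=\mathcal Q(f)+\Lambda h
\end{equation}
with \eqref{eq:bc} has a unique non-negative solution $f=\mathcal Sh$ in $L^1$. With $C=C(\Omega,f_b,T_w)$, it satisfies
\begin{gather}
(\alpha+\Lambda)\|f\|_1\le\Lambda\|h\|_1+m_b,\qquad J:=\int_{\Sigma^+}f\dd\xi\le m_b+L\|f\|_1+\Lambda\|h\|_1,\label{eq:r1}\\
(\alpha+\Lambda)\mathcal E(f)+\int_{\Gamma^+\cup\Sigma^+}|v|^2f\dd\xi\le\Lambda\mathcal E(h)+C(1+J),\label{eq:r2}
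\end{gather}
and
\begin{multline}\label{eq:r3}
(\alpha+\Lambda)\mathcal H(f)+\int_{\Gamma^+}\M\,\Phi(f/\M)\dd\xi+\mathcal I(f)+\int_\Omega\lambda D_n(f)\dd x\\
\le\Lambda\mathcal H(h)+C+C\int_{\Sigma^+\cup\Sigma^-}(1+|v|^2)f\dd\xi .
\end{multline}
\end{lemma}
\begin{proof}
The map $f\mapsto\mathcal G_{\alpha+\Lambda+L}(\mathcal Q(f)+Lf+\Lambda h)$ is a contraction on non-negative $L^1$ functions. Its iterates $f^k$, started from zero, have bounded mass and bounded flux on $\Sigma^+$. Since $\mathcal Q$ conserves energy, $(\alpha+\Lambda+L)\mathcal E(f^{k+1})-L\mathcal E(f^k)$ is bounded above. So the fixed point has finite energy. The balances of mass and energy give \eqref{eq:r1} and \eqref{eq:r2}.

For the entropy we truncate the logarithm. Define $\Phi_N$ by $\Phi_N(1)=0$ and $\dot\Phi_N(t)=\max(-N,\min(\log t,N))$. These functions are convex and Lipschitz, and
\begin{equation}\label{eq:phiN}
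0\le\Phi_N\uparrow\Phi,\qquad-1\le t\dot\Phi_N(t)-\Phi_N(t)=e^{\dot\Phi_N(t)}-1\le t .
\end{equation}
Let $\mathcal H_N$ be $\mathcal H$ with $\Phi_N$ in place of $\Phi$. Multiply \eqref{eq:res} by $l=\dot\Phi_N(f/\M)$ and integrate. By convexity $\int(f-h)l\ge\mathcal H_N(f)-\mathcal H(h)$, and by \eqref{eq:phiN} $\int fl\ge\mathcal H_N(f)-C$.

On the body we change the reference function. By \eqref{eq:phiN}, the derivative of $m\Phi_N(f/m)$ with respect to $\log m$ is bounded in absolute value by $f+m$. Replacing $\M$ by $M_w$ therefore costs at most $C+C\int_{\Sigma^+\cup\Sigma^-}(1+|v|^2)f\dd\xi$. After this change the net flux through $\partial K$ is
\[ \mathcal I_N=\int_{\Sigma^+}M_w\Big(\Phi_N\Big(\frac f{M_w}\Big)-\Phi_N(j)-\dot\Phi_N(j)\Big(\frac f{M_w}-j\Big)\Big)\dd\xi . \]
Its integrand is non-negative and converges to that of $\mathcal I(f)$. We have shown that
\begin{equation}\label{eq:HN}
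(\alpha+\Lambda)\mathcal H_N(f)+\int_{\Gamma^+}\M\,\Phi_N(f/\M)\dd\xi+\mathcal I_N+\frac14\int\lambda B_n\,\ds_N
\end{equation}
is at most the right side of \eqref{eq:r3}, where $\ds_N=(f'f_*'-ff_*)(l'+l_*'-l-l_*)$.

The function $\ds_N$ need not be non-negative, but we can bound it below. If $f'f_*'>ff_*$, then $l+l_*\le2(|l'|+|l_*'|)$. This is clear if one of $l',l_*'$ equals $N$, or if one of $l,l_*$ equals $-N$. Otherwise $l+l_*\le l'+l_*'$, because $\M\M_*=\M'\M_*'$. By symmetry,
\[ \ds_N\ge-3f'f_*'(|l'|+|l_*'|)-3ff_*(|l|+|l_*|). \]
Hence the last term in \eqref{eq:HN} is at least
\[ -3L\int f|l|\ge-3L\big(\mathcal H_N(f)+\|f\|_1+C\big). \]
Since $\Lambda>3L$, it follows that $\mathcal H_N(f)$ is bounded in $N$. So $f|\log(f/\M)|$ is integrable, and $\lambda B_n\ds_N$ has an integrable lower bound independent of $N$. Fatou's lemma in \eqref{eq:HN} gives \eqref{eq:r3}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{approx}]
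By \eqref{eq:r1}--\eqref{eq:r3} and $\alpha>0$, we can choose $A_1,A_2,A_3$, in this order, so that $\mathcal S$ maps the non-empty set
\[ \mathcal K=\{h\ge0:\ \|h\|_1\le A_1,\ \mathcal E(h)\le A_2,\ \mathcal H(h)\le A_3\} \]
into itself. This set is convex. In the weak topology of $L^1$ it is compact and metrizable.

We show that $\mathcal S$ is weakly continuous on $\mathcal K$. Let $h_k\rightharpoonup h$, and suppose that $f_k=\mathcal Sh_k\rightharpoonup f$ along a subsequence. The loss part of $\mathcal Q(f_k)$ is at most $Lf_k$, so it is weakly compact. By \eqref{eq:A} and \eqref{eq:r3}, so is the gain part. Thus both $f_k$ and $v\cdot\nabla_xf_k$ are weakly compact in $L^1$. Under these hypotheses the averaging lemma \cite{GLPS88,DL89} gives $\int f_k\psi\dd v\to\int f\psi\dd v$ in $L^1(\Omega)$ for every bounded measurable $\psi(x,v)$.

For $\varphi\in C_c(\Omega\times\R^3)$ we have
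\[ \int\varphi\,\mathcal Q(f_k)=\int f_k\bigg(\frac1{1+\rho(f_k)/n}\int B_nf_{k*}(\varphi'-\varphi)\dd v_*\dd\sigma\bigg)\dd v\dd x . \]
The bracket is uniformly bounded, and it converges locally in measure by the averaging lemma. Hence $\mathcal Q(f_k)\rightharpoonup\mathcal Q(f)$. The map $\mathcal G_{\alpha+\Lambda}$ is affine and continuous, so it is weakly continuous. Therefore $f$ solves \eqref{eq:res}, and $f=\mathcal Sh$ by uniqueness.

The Schauder--Tychonoff theorem gives a fixed point $f_n=\mathcal Sf_n$. It solves \eqref{eq:app}, and \eqref{eq:r3} with $h=f_n$ is \eqref{eq:ent}.
\end{proof}

\end{document}
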